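# The exact exponent of anomalous heat conduction in disordered harmonic crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the steady heat current $J$ through a mass-disordered harmonic crystal of $N^d$ atoms depends on $N$, for $d=2,3$. For free boundaries and a class of smooth mass distributions of any fixed contrast, we prove that $J$ lies between two constant multiples of $N^{-d/(d+1)}$. This law had so far rested on kinetic theory and numerics. For fixed boundaries we prove $J\le N^{-(d+2)/(d+3)+o(1)}$, so the exponent depends on the boundary condition, as it does in a chain. The main step is an almost Ohmic bound on the phonon transmission, which holds whether or not the modes are localized.

---

It is an old question whether mass disorder alone can give a harmonic crystal a finite heat conductivity. For chains the answer is known rigorously: the current scales as $N^{-1/2}$ or $N^{-3/2}$, depending on the boundary conditions (BCs) [1–4]. In two and three dimensions, Kundu *et al.* [5,6] combined Rayleigh scattering with localization theory to predict $J\sim N^{-d/(d+1)}$ for free BCs. Their numerical exponents were $0.6$ and $0.71$. There has since been much progress on the Anderson model, at weak disorder [7–9] and in the plane [10]. Those results do not control all lengths uniformly as the frequency tends to zero, and we know of no published proof of an exponent for $J$ when $d\ge2$. Here we prove the prediction for free BCs, with no logarithmic loss. The upper bound is the main contribution.

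We state the model and the result, treat long and short waves in turn, and then sum over frequencies.

The sites $x\in\{1,\dots,N\}^d$ carry scalar displacements coupled by unit springs, with periodic BCs in the directions $2,\dots,d$. Let $\Gamma_L,\Gamma_R$ project on the faces $x_1=1,N$, each with $W=N^{d-1}$ sites, and let $\Gamma=\Gamma_L+\Gamma_R$. The force matrix is $\Phi=-\Delta+k'\Gamma$, where $k'=0$ for free BCs and $k'>0$ for fixed BCs. The faces are coupled to Langevin baths with friction $\gamma>0$ and unit temperature difference.

The masses $m_x\in[m_-,m_+]\subset(0,\infty)$ are independent and identically distributed, with mean $1$ and variance $v>0$. We call them *smooth* if their density is
$$\rho(m)\propto e^{-1/u(m)^2}\,\mathbf 1_{u(m)>0}\quad\text{for some }u\in C^\infty(\mathbb R).\tag{1}$$
Two arbitrarily narrow peaks are allowed.

For $z=\omega+i\nu$ with $\nu\ge0$, let $G=(\Phi-z^2m-i\gamma z\Gamma)^{-1}$ and
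$$r=\Gamma_L+2i\gamma z\Gamma_LG\Gamma_L,\qquad t=2i\gamma z\Gamma_RG\Gamma_L,\qquad \Psi=2\sqrt{\gamma|z|}\,G\Gamma_L .$$
Unlabelled matrix norms are Hilbert–Schmidt norms, and $\Psi_x\in\mathbb C^W$ is a row of $\Psi$. The mean current per unit area is [2,5,11]
$$J=\frac1{2\pi}\int_0^\infty T(\omega)\,d\omega,\qquad T(\omega)=\frac{\mathbb E\|t(\omega)\|^2}{W}.\tag{2}$$

**Theorem.** *Let $d=2$ or $3$, let the masses be smooth, and let $N$ be large. For free BCs,*
$$cN^{-d/(d+1)}\le J\le CN^{-d/(d+1)} .$$
*For fixed BCs, $J\le C_\epsilon N^{-(d+2)/(d+3)+\epsilon}$ for every $\epsilon>0$.*

| | $d=2$, heuristic [5] | $d=2$, proved | $d=3$, heuristic [5] | $d=3$, proved |
|---|---|---|---|---|
| Free | $N^{-2/3}$ | $\asymp N^{-2/3}$ | $N^{-3/4}$ | $\asymp N^{-3/4}$ |
| Fixed | $N^{-1}(\ln N)^{-1/2}$ | $\le N^{-4/5+o(1)}$ | $N^{-1}$ | $\le N^{-5/6+o(1)}$ |

Table 1: Dependence of $J$ on $N$.

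***Elementary bounds:*** Write $\mathrm{Av}$ for the average over the masses and over a band $\omega\in[\omega_0,2\omega_0]$, where $4/N\le\omega_0\ll1$. Take $\nu\le\omega_0^{1+d/2}$.

Since $-\mathrm{Im}(zG)^{-1}=\gamma\Gamma+\nu(m+\Phi/|z|^2)$, the matrices $r,t$ are analytic contractions, and $\|\Psi\|_{\rm op}^2\le C/\nu\omega$. Moreover
$$W-\|r\|^2=\|t\|^2+\nu|z|\langle\Psi,(m+\Phi/|z|^2)\Psi\rangle\le\|t\|^2+C\nu\omega\|\Psi\|^2+CW\nu/\omega .\tag{3}$$

Away from sources, Caccioppoli's inequality bounds $\nabla\Psi$ by $C\omega\Psi$ in mean square. The power reaching the right bath is at most the flux through the middle half of the crystal. Hence
$$\|t\|^2\le C(\omega/N)\,\|\mathbf 1_{\rm mid}\Psi\|^2 .\tag{4}$$

The function $h_x=zG_{xx}$ has positive imaginary part, so it is the Stieltjes transform of an even measure $\mu_x$ of mass $1/m_x$. Let $d_x$ be one plus the distance from $x$ to the faces. For $1/N\le\kappa\le1$,
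$$\mu_x[-\kappa,\kappa]\le4\kappa^2\big(G_{xx}(i\kappa)-G_{xx}(2i\kappa)\big)\le C\kappa^d\log(2+1/\kappa d_x).\tag{5}$$
The last step uses the resolvent identity and the maximum principle, which bounds both kernels by that of $(-\Delta+m_-\kappa^2)^{-1}$. Let $l_x$ be the logarithm in (5) at $\kappa=\omega_0$. Then
$$\mathrm{Av}|\Psi_x|^2\le4\,\mathrm{Av}\,(\mathrm{Im}\,h_x/\omega)\le Cl_x\omega_0^{d-2}.\tag{6}$$

***Long waves:*** Let $g$ be the diagonal element of $(-\Delta-\omega^2-i0)^{-1}$ on $\mathbb Z^d$, so that $\mathrm{Im}\,g\asymp\omega^{d-2}$. Fix $A$ and let $\omega^A\le\eta\le\omega^{2+d/2}$. On a torus of side $\lceil\omega^{-A-10}\rceil$, put $\mathcal G=(-\Delta-\omega^2m-i\eta)^{-1}$. The Rayleigh damping, mean free path and diffusion length are
$$\eta_0=v\omega^4\,\mathrm{Im}\,g,\qquad \ell=\frac{\omega}{\eta+\eta_0},\qquad L=\ell\sqrt{1+\eta_0/\eta}.$$
"With high probability" (w.h.p.) means that the failure probability is smaller than any power of $\omega$.

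**Proposition 1.** *For any of the above mass laws, smooth or not, any $\delta,D>0$, and small $\omega$:*

*(a) w.h.p. $|\mathcal G_{xx}-g|\le\omega^{d-2}$;*

*(b) w.h.p. $|\mathcal G_{xy}|\le\omega^D$ whenever $|x-y|\ge\omega^{-\delta}L$;*

*(c) $\eta\sum_{|y-x|\ge R}\mathbb E|\mathcal G_{xy}|^2\le C\omega^{d-2}(e^{-cR/L}+\omega^c)$.*

The proof trades artificial damping for true disorder. This strategy, and the observables of step 3, come from [8], with related arguments in [7,9]. We need them at the acoustic band edge, together with the pointwise decay (b), so we give a separate proof.

We use the matrix Freedman inequality [12]. If an $n\times n$ martingale has increments bounded by $R$, and both predictable quadratic variations are bounded by $S$, then its operator norm ever exceeds $y$ with probability at most $2n\exp[-y^2/(2S+2Ry/3)]$.

*1. Exposure.* Start with the coherent potential [13] $\omega^2+v\omega^4g$ in place of each $\omega^2m_x$. Insert the true masses one at a time, in uniformly random order. Let $U$ be the set of unexposed sites, and give each step the duration $1/|U|$. The total time is $O(|\log\omega|)$.

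In this proof $G$ is the current resolvent, in units in which its initial value $G^0$ has $\mathrm{Im}\,G^0_{xx}=1$. In these units $\eta$ becomes $s_0$ and $\eta_0$ becomes $s\asymp\omega^{2d}$. Place a *port* of weight $s_0$ at every site, and another of weight $s$ at every site of $U$. Norms $\|\cdot\|_p$ and the action of kernels refer to these weights $\sigma_a$.

Ward's identity $\sum_a\sigma_a\bar G_{xa}G_{ay}=\mathrm{Im}\,G_{xy}$ gives $\|G\|_{2\to2}\le1$ and $\|G_x\|_2^2=\mathrm{Im}\,G_{xx}$. Define
$$P_{xy}=|G_{xy}|^2,\qquad K_{xy}=G_{xy}^2,\qquad \mathcal L(f)=\tfrac12\sum_{a,b}\sigma_a\sigma_bP_{ab}(f_a-f_b)^2 .$$

Exposing site $j$ deletes one port and adds $\tau G_{xj}G_{jy}$ to $G_{xy}$. Here $\tau=y/(1-yG_{jj})$, where $-y$ is the change of the diagonal entry. Put $e_j=G_{jj}-G^0_{jj}$. While $|G-G^0|\le1$, step 2 gives $\sqrt s\max|G|^2\le C\omega$. Therefore
$$|\tau|\le C\sqrt s,\qquad \mathbb E\tau=s\,(e_j+O(\omega)),\qquad \mathbb E|\tau|^2=s\,(1+O(\omega)).\tag{7}$$
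Averaging over $j$ turns an increment $s\phi(j)$ into a rate of at most $\|\phi\|_1$.

*2. Initial data.* With $R=1+|x-y|$, stationary phase gives
$$|G^0_{xy}|\le C(\omega R)^{(1-d)/2}e^{-cR/\ell}.$$
For $1/\omega\ll R\le\ell\log^2\omega$, the leading term is a multiple of $(\omega R)^{(1-d)/2}e^{i\varphi-R/2\ell}$, with relative error $O(\omega^c+1/\omega R)$. The gradient of the phase $\varphi$ runs over the nearly spherical frequency surface.

Thus $P^0$ is within a power of $\omega$, in $\ell^1$, of the isotropic free-flight kernel. The kernel $K^0$ carries the extra phase $2\varphi$. At any wave vector its Fourier sum is nonstationary outside a narrow cone of directions, and is therefore small by summation by parts. So, for $\theta=\omega^c$ with $c$ small, and with $\hat P$ the Fourier multiplier of $P^0$,
$$\|G^0_x\|_4^4+\|K^0\|_{2\to2}\le\theta^{24},\qquad |\hat P(q)|\le\frac C{\ell|q|}+\theta^{24},\qquad 1-\hat P(q)\ge c\min(1,\ell^2q^2).\tag{8}$$

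Separate the Fourier modes with $0<\ell|q|\le\omega^{-1/8}$ from the rest. Since $(s_0+s)\ell^d\ge c/\omega$, Cauchy–Schwarz shows that every function on the initial ports splits as
$$f=\mathrm{const}+f_1+f_2,\qquad \|f_1\|_2^2\le(1+C\theta^{24})\mathcal L_0(f),\qquad \|f_2\|_\infty^2\le\theta^{24}\mathcal L_0(f).\tag{9}$$

*3. Bootstrap.* Let $\mathcal L^*(f)$ be the minimum of $\mathcal L_0$ over all extensions of $f$ to the deleted ports. We claim that w.h.p., at all times,
$$|G_{xy}-G^0_{xy}|\le\theta^5,\qquad \|G_x\|_4\le\theta^3,\qquad \|K\|_{2\to2}\le\theta^2,\qquad |\mathcal L-\mathcal L^*|\le\theta^2\mathcal L^* .\tag{10}$$
We stop at the first violation and improve each bound. Until then $\|G\|_{2\to4}\le2$, and all martingale increments below are $O(\omega)$.

We need the following form of Gronwall's lemma. Suppose that $|y|\le F+\int|By|$ pointwise, where $F$ is a constant, $\|B\|_{\infty\to\infty}\le C$ and $\|B\|_{2\to2}\le\omega^{c'}$. Then
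$$\|y\|_\infty\le\omega^{-o(1)}F .\tag{11}$$
Indeed, for each fixed $k$ interpolation gives $\int\|B\|_{k\to k}\to0$, while passing between $\ell^k$ and $\ell^\infty$ costs only $\omega^{-C/k}$.

*The entries.* The variance rate of $G_{xy}$ is at most $C\|G_x\|_4^2\|G_y\|_4^2\le C\theta^{12}$. Its drift is $\sum_{j\in U}sG_{xj}e_jG_{jy}+O(\omega)$. For $x=y$ the sum is $(K\mathbf 1_Ue)_x$, so (11) gives $\|e\|_\infty\le\theta^6\omega^{-o(1)}$. Cauchy–Schwarz then gives the same bound for every entry of $G-G^0$.

*The kernel $K$.* Put $B_{ab}=G_{aj}G_{jb}\bar G_{ab}$. With or without the complex conjugation,
$$|\langle f',Bf\rangle|\le\|G_jf'\|_2\|G_jf\|_2,\qquad \|Bf\|_2\le C\theta^3\|G_jf\|_2,\tag{12}$$
and $\sum_{j\in U}s\|G_jf\|_2^2\le2\|f\|_2^2$. The increment of $K$ is $2\tau B+\tau^2K_j\otimes K_j$, with the unconjugated $B$. It has drift $O(\theta^4)$ and variance rate $O(\theta^6)$. Hence $\|K\|_{2\to2}\le\theta^3\omega^{-o(1)}$.

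*The form $\mathcal L$.* Minimizing over the value at the deleted port adds $s'P_j\otimes P_j$ to the kernel, where $s'=s(1+O(\theta^5))$. The new form is this minimum plus $\mathcal N$, the Dirichlet form of the kernel
$$2\,\mathrm{Re}\,\tau B+(|\tau|^2-s')P_j\otimes P_j .$$
No $\mathcal N$ involves a port that has already been deleted. So $\mathcal L$ is the minimum of $\mathcal L_0+\sum\mathcal N$ over all deleted values, and it suffices to bound $\sum\mathcal N$ relative to $\mathcal L_0$.

The bilinear form of $B$ is $\langle f',fB1-Bf\rangle$. It ignores additive constants, and Ward's identity gives $|B1|\le C|G_j|\min(1,|G_j|)$. The forms of $B$ and of $P_j\otimes P_j$ are therefore at most $C\|G_j(f-a)\|_2\|G_j(f'-a')\|_2$, for any constants $a,a'$. Also
$$\sum_{j\in U}s\|G_j(f-f_j)\|_2^2\le2\mathcal L(f)\le4\mathcal L_0(f).$$
So the relative drift is $O(\theta^5)$, and by (9) the relative increments are $O(\omega)$.

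For the variance, take $\mathcal L_0(f')=1$ and split $f'$ by (9). By (12), the form of $B$ is at most
$$C\theta^3\|G_j(f-f_j)\|_2+C\|\mathbf 1_{|\cdot-j|\le C\theta^{-6}/\omega}\,G_j(f-f_j)\|_2 .$$
Square this and sum over $j$ with weight $s$. The second term is dominated by the Dirichlet form of a translation-invariant kernel with range below $\ell$ and mass $O(\omega\theta^{-18})$. By (8), both terms give $O(\theta^6)\mathcal L_0(f)$. The $P_j\otimes P_j$ part has variance rate $O(\omega^2)$. Thus $|\sum\mathcal N|\le\theta^3\omega^{-o(1)}\mathcal L_0$.

*The fourth moment.* Let $p=|G_x|^2$ and let $f$ be its minimizing extension, so that $\mathcal L_0(f)\le\|p\|_2^2$. The total port weight exceeds $\omega^{-10}$, so the constant in (9) is $O(\theta^{12}\|p\|_2)$. From $\|p\|_2^2=\langle p,f\rangle$ and $\|p\|_1\le2$ we get $\|f_1\|_2\ge\|p\|_2-C\theta^{12}$. Hence
$$\langle p,Pp\rangle\le(1+\theta^5)\|p\|_2^2-(1-\theta^2)\mathcal L_0(f)\le C\theta^{14}.$$
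This bounds the mean rate of the quadratic terms in the increment of $\|G_x\|_4^4$. The quartic terms contribute $O(s)$, and the cubic ones are dominated by these two.

The linear term is $4\,\mathrm{Re}\,\tau G_{xj}(G\phi)_j$, where $\phi=\bar G_x|G_x|^2$ has $\|\phi\|_{4/3}\le\theta^9$. Interpolating the $1\to4$, $4/3\to\infty$ and $2\to2$ norms gives $\|G\|_{4/3\to4}\le\theta^2$. So this term has drift $O(\theta^{14})$ and variance rate $O(\theta^{28})$. Thus $\|G_x\|_4^4\le\theta^{14}\omega^{-o(1)}$, and (10) is proved.

*4. Diffusion.* Let $\sigma$ be the total weight at each site, $\bar\sigma$ its mean, and $\sigma^0=s_0+s$. In terms of ordinary matrix products, the kernel of $\mathcal L^*$ is
$$P^*=\sum_{k\ge0}P^0[(\sigma^0-\sigma)P^0]^k .$$
Let $\Theta$ be the same sum with $\bar\sigma$ in place of $\sigma$. Then $\bar\sigma\Theta$ is the law of a walk with a geometric number of free flights. Its tail is at most $Ce^{-cR/L'}$, where $L'=\ell\sqrt{\sigma^0/\bar\sigma}\le L$.

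Put $Z=|\Theta|^{1/2}$. By (8), $s(Z^2)_{xx}\le\theta^{12}$. The set $U$ is an independent sample conditioned on its size, and the conditioning costs only a polynomial factor in probability. Freedman's inequality therefore gives, w.h.p.,
$$\|Z(\sigma-\bar\sigma)Z\|_{\rm op}\le\theta^2,\qquad \sum_{|y-x|\le\omega^{-\delta}L'}\Theta_{xy}\sigma_y=1+O(\theta^2).\tag{13}$$
It also shows that every cube of side at least $\omega^\delta L'$ has weight within a factor $2$ of its mean. Here and below $\delta\ll c$.

Since $P^*=\Theta-\Theta(\sigma-\bar\sigma)P^*$, (10) and (13) give
$$\|P-\Theta\|_{2\to2}\le C\theta^2 .\tag{14}$$
At the final time, (10) gives (a). For (c), test (14) on plane waves, superpose them into a smooth cutoff in $(x-y)/R$, and use translation invariance of the law.

*5. Long jumps are rare from every site.* Put $R_0=\omega^{-2\delta}L$ and
$$y_x=\sum_a\sigma_aP_{xa}\min(1,|x-a|/R_0).$$
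The term linear in $\tau$ has drift $O(\theta^5)$ and variance rate $O(\theta^6)$. In the quadratic term use subadditivity of the weight. The part depending on $|x-j|$ is cancelled by the deleted port. This gives
$$y\le C\omega^{2\delta}+\int Py .$$

Let $Q\subset Q'$ be concentric cubes of sides $\omega^\delta L'$ and $4\omega^{-\delta}L'$. By (13) and (14),
$$\langle\mathbf 1_Q,P\mathbf 1_{Q'}\rangle\ge(1-C\theta^2\omega^{-d\delta})\|\mathbf 1_Q\|_1 .$$
So the average of $y$ over $Q$ is $O(\omega^\delta)$. If $\Theta'$ is $\Theta$ convolved with the uniform law on such a cube, then $\Theta'y=O(\omega^\delta)$.

By (8), $\bar\sigma|\hat\Theta(q)|\le C/L'|q|+C\theta^{24}$. With (13) and (14) this gives $\|P-\Theta'\|_{2\to2}\le\omega^{\delta/2}$. Also $\|P-\Theta'\|_{\infty\to\infty}\le C$. Now (11) yields $y\le\omega^{\delta/2}$.

*6. Exponential tails.* Define
$$Y_x=\|(e^{\lambda|\cdot-x|}-1)G_x\|_2^2,\qquad \tilde G=e^{\lambda|\cdot-o|}Ge^{-\lambda|\cdot-o|},$$
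for any centre $o$. Divide time into epochs in which $|U|$ halves. Start with $\lambda=\omega^\delta/R_0$, and multiply $\lambda$ by $1-\delta$ after each epoch. We show inductively that:

- at the start of an epoch, $Y\le\omega^{\delta^2/3}$ and $\|\tilde G\|_{2\to2}\le\omega^{-\delta}$;
- throughout the epoch, $Y\le1$ and $\|\tilde G\|_{2\to2}\le\omega^{-\delta-\delta^2}$.

The first pair of bounds holds initially, because $G^0$ decays on the scale $\ell\ll1/\lambda$. The second pair implies the first for the next epoch. For $Y$ this is Hölder's inequality with step 5, and for $\tilde G$ it is the three-lines theorem.

Within an epoch, stop when the second pair fails. The vector defining $Y_x$ has drift $O(\theta^4)$, by the bound on $\tilde G$. Its squared increments, summed over the possible $j$, are at most $C(Y+PY)_x$. Since $\|P\|_{p\to p}\le2$, the mean of $\|Y+\theta\|_p^p$ grows at a rate at most $C_p$.

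Next let $S$ be the Hermitian dilation of $\tilde G$, in an orthonormal basis, and let $p$ be even. Before the port is deleted, the increment of $S$ is $SES$. Here $E$ lives on the two coordinates belonging to $j$ and has norm $|\tau|/s$. Let $n_k$ be the trace of $|S|^k$ over those coordinates, so that $n_2\le Cs$.

By log-convexity of $n_k$, a term of $\mathrm{tr}(S+SES)^p$ with $k\ge2$ increments is at most
$$C(|\tau|/s)^kn_2^{k-1}n_{p-k+2}\le Cn_{p-k+2}.$$
The linear term has mean rate at most $C_p\theta^4\,\mathrm{tr}\,S^p$, and deleting a port lowers the trace. So the mean of $\mathrm{tr}(1+S^p)$ also grows at a rate at most $C_p$.

Markov's inequality with large $p$ closes the induction. At the end $\lambda\ge\omega^{C\delta}/L$ and $Y\le1$. Since $\delta$ is arbitrary, (b) follows. ∎

***Short waves:*** When $N$ exceeds every power of $1/\omega$, perturbation theory is no longer available to us.

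**Proposition 2.** *For smooth masses and any $\epsilon,\omega_1>0$, there is $\epsilon'>0$ such that $T(\omega)\le CN^{-1+4\epsilon}$ for $N^{-\epsilon'}\le\omega\le\omega_1$.*

Averaging over a Cauchy potential is equivalent to absorption [14]. Truncated Cauchy laws are used in [10], at single resonant sites. We instead hide them in the mean masses of large boxes, and reveal the crystal from left to right. The reflection matrix then becomes a bounded martingale, whose increments we bound from below.

*1. Slow boxes.* Put $V=-\omega^2m$. Choose
$$\Lambda=\omega^2(\log N)^{-2/3},\quad b=\Lambda^{-1}\log\log N\qquad\text{if }\omega\ge(\log N)^{-1/20},$$
and $\Lambda=\omega^{300}$, $b=\omega^{-193}$ otherwise. Because $d\le3$, in both cases
$$\Lambda/\omega^2=o\big((\log N)^{-1/2}\big),\qquad (\Lambda/\omega^2)^2b^d=o(\log N).\tag{15}$$
Take $\epsilon'$ so small that $b^d$ and $1/\Lambda$ are at most $N^{\epsilon/10}$.

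Cut the interior of the crystal into *windows* of $w=\lceil N^{2\epsilon}\rceil$ layers. Take $d+1$ diagonally staggered grids of boxes with sides in $[b,2b]$. Each site is then at distance at least $cb$ from the walls of some grid. Keep the boxes that lie inside a window.

On a box $B$, let $\hat\chi_B\in[0,1]$ vanish on the walls, equal $1$ at distance $cb/2$ from them, and have slope $O(1/b)$. If $B$ belongs to grid $j$, let $\chi_B$ be the restriction of $\hat\chi_B$ to the layers $x_1\equiv2j,2j+1\pmod{2d+2}$. The $\chi_B$ have disjoint supports.

Fix a small $\epsilon_0$, and put $\varphi=(\hat\chi_B-\epsilon_0)_+$ and $\Omega=\{\hat\chi_B\ge\epsilon_0/2\}$. With probability $1-O(N^{-10})$, every Hilbert-space-valued $F$ with $\|(\Phi+V)F\|\le C\Lambda\|F\|$ pointwise on $B$ obeys
$$|\langle F,[\Phi,\varphi]F\rangle|\le o(\Lambda)\,\|\mathbf 1_\Omega F\|^2 .\tag{16}$$
For the first choice of $\Lambda$ this is immediate, since $1/b=o(\Lambda)$.

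For the second choice, let $R=\omega^{-152}$. Call $x$ regular if every solution of $(\Phi+V-i\Lambda)\psi=0$ in the cube of radius $R$ about $x$ satisfies $|\psi_x|\le\omega^D\max|\psi|$. By Proposition 1(b) and Green's formula, $x$ is regular w.h.p.

Consider the shells of radii $3Rk$ about a site, for $k\le\log^2N\le\omega^{-40}$. These are, independently, entirely regular w.h.p. The Dirichlet resolvent inside a shell is bounded by $1/\Lambda$. So for large $D$, the maximum of a solution inside a regular shell is at most half its maximum inside the next shell.

Let $G'=(\Phi+V-i\Lambda)^{-1}$ on the window. Except with probability $e^{-c\log^2N}$, its rows near $\mathrm{supp}\,\varphi$ are then smaller than any power of $N$ beyond the distance $R'=4R\log^2N=o(b)$. On that support, therefore, $F=G'\mathbf 1_\Omega(\Phi+V-i\Lambda)F$ up to a negligible error. A partition into cubes of side $R'$ gives
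$$\|G'^*[\Phi,\varphi]G'\|_{\rm op}=\|[\varphi,G']\|_{\rm op}\le CR'/b\Lambda ,$$
and (16) follows. Property (16) survives any $O(\Lambda)$ change of $V$.

*2. Hidden shifts.* Put $\sigma_0=N^{-\epsilon}$ and $\sigma_*=N^{-50}$. At distance $y$ from the ends of a window, put $\sigma=\min(\sigma_0,\sigma_*e^{y/b})$. Let $\sigma_B$ be the value at the centre of $B$, and let $\Sigma=\sigma_*+\sum_B\sigma_B\chi_B$ on the window.

A solution with bounded potential is controlled locally by its values on two adjacent layers. For such solutions,
$$\|\sigma^{1/2}F\|\le C\|\Sigma^{1/2}F\|,\qquad \|\mathbf 1_\Omega F\|^2\le C\epsilon_0^{-1}\|\chi_B^{1/2}F\|^2 .\tag{17}$$

We claim that, up to an error $O(N^{-10})$ in total variation,
$$V=V^0+\xi+\sum_B\zeta_B\chi_B+\sigma_*\mathcal C,\tag{18}$$
with independent terms and independent windows. The terms are as follows.

- $V^0$ is bounded.
- The $\xi_x/\epsilon_0\Sigma_x$ are independent, with a fixed density on $[-1,1]$ of finite Fisher information.
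- $\zeta_B$ has density proportional to $\vartheta(\zeta/\Lambda)/(\zeta^2+\sigma_B^2)$, where $\vartheta$ is a smooth cutoff on $[-1,1]$ that equals $1$ on $[-\frac12,\frac12]$.
- The $\mathcal C_x$ are independent standard Cauchy variables.

The last term is too small to change a smooth law appreciably. For the others, let $p$ be the product density of the masses on $\mathrm{supp}\,\chi_B$. Sites outside all supports are treated singly in the same way. For any fixed $\alpha,D$ and any $|y|_\infty\le C\Lambda/\omega^2$,
$$\int\big(|\partial^\alpha p(m)|-N^{\epsilon/8}p(m+y)\big)_+dm\le N^{-D}.\tag{19}$$

To see this, note that by (1) we may discard the set where some $u(m_x)\le(C_D\log N)^{-1/2}$. On the rest, $|\partial^\alpha p|\le(\log N)^Cp$. By (15), the variables $X_x=\log[\rho(m_x)/\rho(m_x+y_x)]$ satisfy
$$X_x=y_x(u^{-2})'+O(y_x^2u^{-4}),\qquad |X_x|=o(u^{-2}).$$
The linear term has mean zero. So on this set $\mathbb E\,e^{k\sum X_x}\le2e^{C_k\sum y_x^2}=N^{o(1)}$ for each $k$, and Markov's inequality gives (19).

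Let $Q$ be convolution with the law of the mass shift produced by $\xi+\zeta_B\chi_B$. Put $p^0=\sum_{i<k}(1-Q)^ip$, so that $Qp^0=p-(1-Q)^kp$. The event $|\zeta_B|>\sqrt{\sigma_0}$ has probability $O(\sqrt{\sigma_0})$. On its complement, write each difference as an integral of derivatives.

This bounds $|(1-Q)^ip|$ by $N^{-i\epsilon/4}$ times an average of translates of $|\partial^\alpha p|$. For large $k$, both $Qp^0-p$ and, by (19), the negative part of $p^0$ are negligible. The normalized positive part of $p^0$ defines $V^0$, which proves (18).

*3. The shifts act as an absorber.* Fix a window in which $V^0$ satisfies (16). Condition on everything except its variables $\mathcal C$ and $\zeta$. Since $r$ is bounded and analytic in the lower half-plane of each $V_x$, averaging over $\mathcal C$ replaces $\sigma_*\mathcal C$ by $-i\sigma_*$.

For $\zeta_B$, use an almost analytic extension of $\vartheta$ [15]. For analytic $F$, Stokes' theorem gives
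$$\mathbb EF=F(-i\sigma_B)+\int\big(F(\zeta)-F(-i\sigma_B)\big)\,d\kappa(\zeta).$$
The complex measure $\kappa$ lives on $|\zeta|\le2\Lambda$, $y=-\mathrm{Im}\,\zeta>0$. Its density is at most $C_k\sigma_B\Lambda^{-3}(y/\Lambda)^k$.

Drop the part $y<2\sigma_0$, and call the resulting functional $\mathsf E$. For large $k$ it differs negligibly from $\mathbb E$ on bounded analytic functions, and so does its product over the boxes. We omit such negligible errors from now on.

In the spirit of the pseudomode method [16], put $\pi=2|\kappa|$ and introduce the Hilbert norm
$$\|F\|^2=|\mathsf EF|^2+\int|F-\mathsf EF|^2d\pi .$$
Since $\kappa$ has small total mass, $|\mathsf E(FF')|\le\|F\|\|F'\|$. This inequality persists in the tensor product over all boxes, in which $\Psi$ now takes its values.

Let $\tilde\zeta=\zeta+i\sigma_B$. Multiplication by $\tilde\zeta$ has norm $O(\Lambda)$, and $\mathsf E(\tilde\zeta F)=\int\tilde\zeta F\,d\kappa$. Expanding the inner product gives
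$$\mathrm{Im}\langle F,\tilde\zeta F\rangle\le-\tfrac12\int y|F|^2d\pi+C\Lambda\|F\|\int|F|\,d\pi\le C\sigma_B\|F\|^2 .\tag{20}$$

Let $F_\zeta$ be $\Psi$ with $\zeta_B$ frozen at a point $\zeta$ in the support of $\pi$. Pair its equation with $\varphi F_\zeta$ and take imaginary parts. Using (16), (17), and (20) for the other boxes, we get
$$y\langle F_\zeta,\varphi\chi_BF_\zeta\rangle\le o(\Lambda)\|\chi_B^{1/2}F_\zeta\|^2 .$$
Since $\chi_B^2\le(\varphi+\epsilon_0)\chi_B$, it follows that $\|\chi_BF_\zeta\|^2\le3\epsilon_0(\Lambda/y)\|\chi_B^{1/2}F_\zeta\|^2$. By Cauchy–Schwarz,
$$\Lambda\int\|\chi_BF_\zeta\|\,d\pi\le C\sqrt{\epsilon_0\sigma_BD_B},\qquad D_B=\int y\|\chi_B^{1/2}F_\zeta\|^2d\pi .\tag{21}$$

Let $\Psi^0$ be the solution with potential $V^0-i\Sigma$ in the window and with the crystal cut off at the window's right end. Put $\beta=\|\Sigma^{1/2}\Psi^0\|^2$. Where $\sigma=\sigma_0$, the local form of (17) shows that the flux decays at a rate $c\sigma_0$ per layer. So $\Psi^0$ is negligible at the right end. Extended by zero, it solves the equation whatever lies further right.

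Now $\Xi=\Psi-\Psi^0$ solves the equation of $\Psi^0$ with source $-(\xi+\sum_B\tilde\zeta_B\chi_B)\Psi$. Pair this with $\Xi$ and use (20) and (21):
$$\|\Sigma^{1/2}\Xi\|^2+\tfrac12\sum_BD_B\le\epsilon_0\|\Sigma^{1/2}\Xi\|\|\Sigma^{1/2}\Psi\|+C\sum_B\big(\|\mathbf 1_B\Psi\|+\|\mathbf 1_B\Psi^0\|\big)\sqrt{\epsilon_0\sigma_BD_B}.$$
For small $\epsilon_0$, (17) turns this into
$$\|\Sigma^{1/2}\Xi\|^2+\sum_BD_B\le C\epsilon_0\beta .\tag{22}$$
The bilinear bound on $\mathsf E$ now gives
$$\sum_x\Sigma_x\|\mathsf E(\Psi_x\otimes\Psi_x)-\Psi^0_x\otimes\Psi^0_x\|\le\beta/2 .\tag{23}$$

*4. The martingale.* Let $M_i$ be the mean of $r$ given all variables up to the end of window $i$. The numbers $a_i=W-\mathbb E\|M_i\|^2$ decrease with $i$, and $a_i\ge\mathbb E\|t\|^2$.

Let $M$ be the mean of $r$ given everything to the left of window $i$, together with that window's $V^0$ and $\xi$. The same conditional mean of $\Psi$ carries the flux $W-\|M\|^2$ into the window. Pair its equation with itself, times a cutoff that falls from $1$ to $0$ across the region $\sigma=\sigma_0$. By (17), (21) and (22), this flux is at most $C\beta$. Setting $\beta=0$ when (16) fails, we obtain
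$$a_i\le C\,\mathbb E\beta+CWN^{-10}.$$

Reciprocity gives $\partial r/\partial V_x=-\frac i2\Psi_x\otimes\Psi_x$. Apply Bessel's inequality to the score functions of the $\xi_x$, and then Cauchy–Schwarz and (23):
$$\mathrm{Var}_\xi M\ge c\sum_x\Sigma_x^2\,\|\mathbb E_\xi\,\partial M/\partial\xi_x\|^2\ge\frac{c\beta^2}{Ww}.$$
Hence $a_{i-1}-a_i\ge ca_i^2/Ww$ as long as $a_i\ge W/N$. So $1/a_i$ gains at least $c/Ww$ in each of the roughly $N/w$ windows, and $T\le Cw^2/N$. ∎

***Upper bounds on the current:*** Above a large constant $\omega_1$, an expansion in the springs shows that the contribution to (2) is exponentially small. By Proposition 2, the range $N^{-\epsilon'}\le\omega\le\omega_1$ contributes $O(N^{-1+4\epsilon})$. The range $\omega\le4/N$ contributes $O(1/N)$.

For the remaining dyadic bands, put $X=N\omega_0^{d+1}$, the thickness in Rayleigh mean free paths. We claim that
$$\mathrm{Av}\,T\le C\omega_0^{d-1}\min(1,X^{-1+2\epsilon}).\tag{24}$$
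The first bound is (4) and (6) at $\nu=0$.

For large $X$, take $\nu=X^{-1+2\epsilon}/N$ and $\eta=2\omega\nu$, so that $L\asymp NX^{-\epsilon}$. Since $\|r\|^2$ is subharmonic, the Poisson average of the real-frequency transmission is at most $W-\|r(z)\|^2$. By (6), the last two terms of (3) contribute $CW\omega_0^{d-1}X^{-1+2\epsilon}$. It remains to bound $\|t(z)\|^2$.

Cover the middle of the crystal by finitely many cubes of side $N/16$. Around each, take nested cubes $Q_0\supset\dots\supset Q_k$, with $k=C\log X$ and gaps $cN/k$. Take a smooth cutoff $\chi$ equal to $1$ near $Q_0$, and embed its support in the torus of Proposition 1, with damping $\eta m_+$. Then $\chi\Psi=\mathcal G\alpha$, where
$$\alpha=[-\Delta,\chi]\Psi-i\eta(m_+-m)\chi\Psi,\qquad \|\alpha\|_{\rm op}\le\frac{C\omega}{N\sqrt\eta}.$$
Hence
$$\|\mathbf 1_{Q_{j+1}}\Psi\|\le(1-m_-/m_+)\|\mathbf 1_{Q_j}\Psi\|+\|\mathbf 1_{Q_{j+1}}\mathcal G\mathbf 1_{Q_j^c}\|\,\|\alpha\|_{\rm op}.$$
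The last term has mean square at most $CN^d\omega^{d-2}X^{-3}$. This follows from Proposition 1(c) if $X\le\omega^{-c/5}$, and from 1(b) otherwise. Iterating and using (4) gives $\mathrm{Av}\|t\|^2\le CW\omega_0^{d-1}X^{-3}$, which proves (24).

By (24), a band contributes at most
$$CN^{-d/(d+1)}X^{d/(d+1)}\min(1,X^{-1+2\epsilon})$$
to $J$. For small $\epsilon$ the sum over dyadic bands converges, so $J\le CN^{-d/(d+1)}$.

For fixed BCs there is a further bound. Cut $\Psi$ off at distance $1/\omega$ from the right face, and apply $\Phi-i\gamma\omega\Gamma+\omega^2$. The result has norm at most $C\omega^2\|\mathbf 1_{\rm layer}\Psi\|$. For each transverse mode, the inverse of this operator between the face and depth $n$ is at most $Ce^{-c\omega n}/k'$. So
$$\|t\|^2\le C\omega^4\|\mathbf 1_{\rm layer}\Psi\|^2,$$
and (6) gives $\mathrm{Av}\,T\le C\omega_0^{d+1}$. This crosses (24) near $\omega_0=N^{-1/(d+3)}$. Summing the smaller of the two bounds proves the theorem for fixed BCs.

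***Lower bound for free boundaries:*** Take $\nu=1/N$, and let $X=N\omega_0^{d+1}$ be a small constant. Since $\|t\|^2$ is subharmonic,
$$J\ge c\omega_0\,\mathrm{Av}\|t(z)\|^2/W .$$

Let $t^0$ belong to the ordered crystal in which $z^2m_x$ is replaced by $z_*^2=z^2+vz^4g$. Let $\Pi$ project on the transverse wave vectors $|q|\le\omega_0/2$. Each such mode is a chain with wave number $k\asymp\omega$ and $0\le\mathrm{Im}\,k\le C/N$. Its ends reflect with amplitude close to $(k-\gamma\omega)/(k+\gamma\omega)$.

So each mode has transmission at least $c$ and Green function $O(1/\omega)$. In trace norm this gives $\|\Pi t^0\|_{\rm tr}\ge cW\omega^{d-1}$. The resolvent identity gives
$$\|\Pi(\mathbb Et-t^0)\|_{\rm tr}\le C\omega^{(d-2)/2}\sum_x\big|\mathbb E(z^2m_x-z_*^2)\Psi_x\big| .\tag{25}$$

Let a prime denote resampling of $m_x$. Then
$$\mathrm{Cov}(f(m_x),\Psi_x)=\tfrac12z^2\,\mathbb E(f-f')(m_x-m_x')G'_{xx}\Psi_x .$$
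Apply this with $f=m_x$, and again with $f=\frac12\mathbb E'(m_x-m'_x)^2$. Each term of the sum in (25) is then at most
$$C\omega^4\,\mathbb E\big(|G'_{xx}-g|+\omega^{d-2}\big)|\Psi_x| .$$

Suppose first that $d_x\ge\omega_0^{-1-d/2}$. At $\nu'=1/d_x$, compare the column $G_x$ with the torus column $\mathcal G_x$ at $\eta=\omega/d_x$, cut off smoothly at radius $d_x/4$. By Proposition 1(a) and Ward's identity, the residual source has squared norm $O(\eta\omega^{d-2})$. So w.h.p. $|G_{xx}-g|\le C\omega^{d-2}$ at $\nu'$.

For $\nu''\le\nu'$ we have $|h_x'|\le\mathrm{Im}\,h_x/\nu''$ and $\mathrm{Im}\,h_x\le C\omega^{d-1}\nu'/\nu''$. Combining these with (6) and integrating down to $\nu$ gives
$$(\mathrm{Av}|G_{xx}-g|^2)^{1/2}\le C\omega_0^{d-2}\sqrt{N/d_x}.$$
For the remaining sites, (5) and Young's inequality give the bound $Cl_x\omega_0^{d-2}\sqrt{N\omega_0}$.

Summing over $x$, the band average of (25) is at most $CW\omega_0^{d-1}(X+\sqrt X)$. For small $X$ this is less than half the lower bound on $\|\Pi t^0\|_{\rm tr}$. Since $\Pi$ has rank $O(W\omega_0^{d-1})$, we get $\mathrm{Av}\|t\|^2\ge cW\omega_0^{d-1}$. Therefore $J\ge c\omega_0^d=c'N^{-d/(d+1)}$. ∎

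To summarize, the conductivity $NJ$ of the crystal with free faces grows exactly as $N^{1/3}$ in two dimensions and as $N^{1/4}$ in three. Clamping the faces lowers the exponent.

Two questions are not settled here. The lower bound and (24) hold for every bounded nondegenerate mass law, including the binary one, but Proposition 2 needs (1). The full upper bound for strictly binary masses is therefore not proved. For fixed BCs we have only an upper bound. It matches what one gets by adding the contact and bulk resistances frequency by frequency, so we expect it to be sharp. In that case the Fourier law proposed in [5] for three dimensions would fail.
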